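\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand\Gr{{\mathcal Q}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cF{{\mathcal F}}
\newcommand\cI{{\mathcal I}}
\newcommand\cL{{\mathcal L}}
\newcommand\cO{{\mathcal O}}
\newcommand\OO{{\mathbb O}}
\newcommand\tO{\widetilde{\mathbb O}}
\newcommand\hO{\widehat{\mathbb O}}
\newcommand\Ql{{\bar{\mathbb Q}}_\ell}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\Ga{{\mathbb G}_a}
\newcommand\fg{{\mathfrak g}}
\newcommand\sA{{\mathsf A}}
\newcommand\sB{{\mathsf B}}
\newcommand\sJ{{\mathsf J}}
\newcommand\sM{{\mathsf M}}
\newcommand\sR{{\mathsf R}}
\newcommand\sS{{\mathsf S}}
\newcommand\sU{{\mathsf U}}
\newcommand\rH{{\rm H}}
\newcommand\RGc{{\rm R}\Gamma_c}
\newcommand\vp{\varpi}
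\newcommand\tbox{\,\tilde\boxtimes\,}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Av{Av}

\begin{document}
\title[Casselman--Shalika formula and nilpotent orbits]
{The geometric Casselman--Shalika formula for an arbitrary nilpotent orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the geometric Casselman--Shalika formula from the generic character
to the character attached to any nilpotent orbit. The resulting cohomology of
spherical perverse sheaves is computed, in each degree, by the functions on a
finite cover of the Barbasch--Vogan dual orbit.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a split semisimple group over $k={\mathbb F}_q$. Put
$\cO=k[[\vp]]$ and $F=k(\!(\vp)\!)$, and let $\Gr$ be the affine Grassmannian,
with base point $e_0$. A dominant cocharacter $\lambda$ indexes a spherical
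intersection complex $\cA_\lambda$ on $\Gr$ and an irreducible representation
$V(\lambda)$ of the dual group $G^\vee$. Let $U$ be a maximal unipotent
subgroup of $G$. For $\nu$ dominant, a generic character of $U(F)$ of conductor
$U(\cO)$ defines a local system $\cL$ on the orbit $S_\nu$ of $\vp^\nu e_0$.
The geometric Casselman--Shalika formula states that
$$
\RGc(S_\nu,\cA_\lambda\otimes\cL)[2\langle\rho,\nu\rangle]
\cong\Hom_{G^\vee}(V(\lambda),V(\nu))^* .
$$
It was conjectured in \cite{FGKV}, and proved by Ng\^o and Polo
\cite[Theorem 3.2]{NP} and by Frenkel, Gaitsgory and Vilonen \cite{FGV}.

The generic character corresponds to the regular nilpotent orbit. After Kawanaka
\cite{Kawanaka} and M{\oe}glin--Waldspurger \cite{MW}, every nilpotent element
$f$ has Fourier coefficients of its own. The Dynkin cocharacter $h$ of $f$ grades
the Lie algebra of $G$. The part of degree $\geq2$ is the Lie algebra of a
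unipotent group $N$, and $f$ defines a character of $N(F)$. We obtain a local
system $\cL$ on the orbit $S_N$ of $e_0$ under $N(F)$.

Our purpose is to extend the formula to all these characters. Let $\OO$ be the
nilpotent orbit of $G^\vee$ dual to $f$ in the sense of Barbasch and Vogan
\cite{BV}. We characterize a finite cover $\tO$ of $\OO$ in terms of $G^\vee$
and $h$ alone, and prove that
$$
\rH_c^{-i}(S_N,\cA_\lambda\otimes\cL)^*\cong
\Hom_{G^\vee}\bigl(V(\lambda),\Ql[\tO]^i\bigr),
$$
where linear functions on $\OO$ have degree $2$. Both sides vanish for odd $i$.
Frobenius acts on $\rH_c^{-2i}$ by $q^{-i}$ times a deck transformation. More
generally, for each dominant $\nu$ there is an intersection complex $\cI_\nu$,
with coefficients in $\cL$, such that
$$
\rH^{2\langle\rho,\nu\rangle-i}(\Gr,\cA_\lambda\otimes\cI_\nu)^*\cong
\Hom_{G^\vee}\bigl(V(\lambda),V(\nu)\otimes\Ql[\tO]^i\bigr).
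$$
For $f$ regular, $\tO$ is a point and this is the theorem of Ng\^o and Polo. For
$f=0$, the ring $\Ql[\tO]$ is that of the nilpotent cone. The two formulas are
then Lusztig's description of the stalk of $\cA_\lambda$ at $e_0$ \cite{Lusztig}
and Ginzburg's computation of extensions between the $\cA_\lambda$
\cite{Ginzburg}. We also show that the Fourier coefficients of $\cA_\lambda$ along
all the other orbits of $N(F)$ are stalks of an explicit intersection complex.
We do not give a closed formula for each of these other stalks.

The formula for $U$ has been extended to arbitrary conductors \cite{FGV}, to
modular coefficients \cite{BGMRR}, to mixed characteristic \cite{ILZ}, and to
motivic and Betti sheaves \cite{CHS,Sandvik}. These results all concern
characters of the maximal unipotent subgroup. For certain other orbits, such as
those of the Bessel and Shalika models, multiplicity one leads to formulas for
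spherical functions; see \cite{Sakellaridis}. That the dual orbit should appear
in general is a form of the S-duality predicted in \cite{GW,CDT}; see
\cite{BZSV,Nakajima} for its mathematical setting and \cite{BFN} for related
results in type $A$. We know of no earlier proof of the formulas above for
general $f$. Covers of $\OO$ were attached to $f$ by Losev, Mason-Brown and
Matvieievskyi \cite{LMM}. Using their results, we identify $\tO$ with their cover
when the characteristic is very good. The two main theorems hold in every
characteristic and do not depend on \cite{LMM}.

Sections 1 and 2 contain notation and known results, and section 3 the
statements. In sections 4 and 5 we replace $S_N$ by an affine space of finite
dimension on which $\cL$ is clean, as is done for $U$ in \cite{BGMRR}, and we
deduce purity. The main input there is Kempf's theory of instability.

The cohomology groups for all $\lambda$ together form a graded algebra, by the
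construction of \cite{ABG}. In section 6 we show by fusion, as in \cite{MV,BFN},
that this algebra is commutative. The central step is section 7. There we prove
that its canonical module is free on its $G^\vee$-invariants, by an argument
modelled on that of Larson and Sweedler for Hopf algebras \cite{LS}. The invariant
volume form of a nilpotent orbit then forces the algebra to be the ring of
functions on a cover. In section 8 we identify the orbit and the cover, by means
of loop rotation and a theorem of Bezrukavnikov and Finkelberg \cite{BF}.
Section 9 completes the proofs.

\section{Notation}

Fix a split maximal torus $T$ and a Borel subgroup $B=TU$. We write $W$ for the
Weyl group, $2\rho$ for the sum of the positive roots, $X^\vee$ for the lattice of
cocharacters and $X^\vee_+$ for the dominant ones. The Killing form on $X^\vee$ is
denoted $(\,,\,)$ and its norm $|\ |$.

Let $h\in X^\vee_+$ be the Dynkin cocharacter of a nilpotent orbit in the complex
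Lie algebra of the same type as $G$. It grades $\fg={\rm Lie}(G)=\bigoplus\fg_j$.
Let $M$, $U_h$, $U_h^-$, $P^-$ and $N$ be the subgroups corresponding to $\fg_0$,
$\fg_{>0}$, $\fg_{<0}$, $\fg_{\leq0}$ and $\fg_{\geq2}$. Let $f$ be a linear form
on $\fg_2$, defined over $k$ and extended by zero on the other $\fg_j$. We say
that $(h,f)$ is a {\it nilpotent datum} if $h$ is optimal for $f$:
\begin{enumerate}
\item[(O)] if $g\in G(\bar k)$ and $\mu\in X^\vee\otimes{\mathbb Q}$, and if
$f\circ\Ad(g)$ vanishes on the weight spaces of $\mu$ in $\fg$ of weight $<2$,
then $|\mu|\geq|h|$.
\end{enumerate}
If the hypothesis of (O) holds with $\mu=h$, then $g\in P^-$, by Kempf's
uniqueness theorem \cite{Kempf}. In very good characteristic $\fg\cong\fg^*$, and
nilpotent data are, up to conjugacy, the nilpotent elements with their associated
cocharacters \cite{Premet}. In any characteristic they represent all the
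Hesselink strata of the nullcone of $\fg^*$, so every $h$ occurs after a finite
extension of $k$ \cite{CP}. We fix a nilpotent datum throughout.

\begin{lemma}\label{semistable}
Let $m\in M(\bar k)$ and $\nu\in X^\vee$. If $f\circ\Ad(m)$ vanishes on each
$\fg_\alpha\subset\fg_2$ with $\langle\alpha,\nu\rangle<0$, then $(\nu,h)\geq0$.
\end{lemma}

\begin{proof}
Apply (O) to $\mu=h+\epsilon\nu$ for small rational $\epsilon>0$.
\end{proof}

The dual group $G^\vee$ is taken over $\Ql$. Let $\sS$ be the symmetric algebra of
$\fg^\vee$, with $\fg^\vee$ in degree $2$, and let $\sU$ be the enveloping algebra,
filtered accordingly. Let $\sU_{h/2}$ be the quotient of $\sU$ with infinitesimal
character $h/2$. It has a unique maximal two-sided ideal, whose preimage in $\sU$
we call $\sJ$. The associated variety of $\sJ$ is the closure of a nilpotent orbit
$\OO\subset(\fg^\vee)^*$. This is the {\it dual orbit} \cite[Appendix]{BV}. In type
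$A$ it is given by the transposed partition.

A {\it cover} of a nilpotent orbit will mean a connected finite \'etale cover,
equivariant for the adjoint group $G^\vee_{\rm ad}$. For a cover $\OO'$, the ring
$\Ql[\OO']$ is finite over $\sS$. It has a unique grading compatible with that of
$\sS$; this grading is nonnegative, with only the constants in degree $0$.

A {\it quantization} of $\OO'$ is a filtered $G^\vee$-algebra $\sB$, with an
equivariant filtered homomorphism $\sU\to\sB$ whose associated graded map is
$\sS\to\Ql[\OO']$, such that $\fg^\vee$ acts on $\sB$ by commutators. We call a
cover of $\OO$ {\it admissible} if it has a quantization for which $\sU\to\sB$
factors through $\sU_{h/2}$. The kernel is then a prime ideal contained in $\sJ$
with the same associated variety, so it equals $\sJ$ \cite[3.6]{BK}.

\section{The affine Grassmannian}

We write $LG$ and $K=L^{\geq0}G$ for the loop and arc groups, so that $\Gr=LG/K$.
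We use the same notation for subgroups of $G$. The group $U_{\alpha,i}$ is the
image of $a\mapsto U_\alpha(a\vp^i)$. Put $e_\nu=\vp^\nu e_0$,
$\Gr_\lambda=Ke_\lambda$ and $S_\nu=LUe_\nu$. Recall that
$\bar S_\nu=\bigcup_{\nu'\leq\nu}S_{\nu'}$.

All complexes are bounded and constructible, and those on $\Gr$ have support of
finite type. Cohomology and morphisms are taken over $\bar k$, and
$\Hom^\bullet(A,B)=\bigoplus_i\Hom(A,B[i])$. We fix $q^{1/2}\in\Ql$. The Satake
equivalence \cite{MV} is written $V\mapsto\cA_V$. The sheaves $\cA_V$ are
normalized to have weight $0$, and the equivalence then commutes with Frobenius.
We put $\delta=\cA_0$.

Representations of $G^\vee$ act, by convolution on the right, on the derived
category $D(\Gr)$ and on its equivariant versions. For an object $E$ of one of
these categories, define a graded $G^\vee$-algebra $\sA(E)$ by
$$
\Hom_{G^\vee}(V,\sA(E))=\Hom^\bullet(E*\cA_V,E).
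$$
The product of $a:E*\cA_V\to E$ and $b:E*\cA_{V'}\to E$ is $b\circ(a*\cA_{V'})$.
Since $\cA_{V^*}$ is dual to $\cA_V$, we have, compatibly with composition,
\begin{equation}\label{modules}
\Hom^\bullet(E*\cA_V,E*\cA_{V'})=
\Hom_{\sA(E)}(\sA(E)\otimes V,\sA(E)\otimes V')^{G^\vee}.
\end{equation}

Let $\sU_\hbar$ be the Rees algebra of $\sU$, with $\hbar$ in degree $2$. An
equivariant left $\sU_\hbar$-module has a right action given by
$m\xi=\xi m-\hbar\,\xi.m$ for $\xi\in\fg^\vee$, where the dot denotes the derivative
of the action of $G^\vee$. Let $\Gm$ act on $K$ and $\Gr$ by loop rotation.

\begin{theorem}[\cite{BF}]\label{derived}
In $D_{K\rtimes\Gm}(\Gr)$ one has $\sA(\delta)=\sU_\hbar$. Under
\eqref{modules}, convolution of morphisms corresponds to the tensor product of
bimodules. On invariants, the identification
$\rH^\bullet_{G\times\Gm}({\rm pt})=Z(\sU_\hbar)$ is that of Harish-Chandra.
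\end{theorem}

The stalks of $\cA_V$ at $e_0$ lie in even degrees, with Frobenius eigenvalue $q^i$
in degree $2i$. So the algebra $\sA(\delta)$ for a connected subgroup of
$K\rtimes\Gm$ is obtained from $\sU_\hbar$ by extension of scalars. In $D_K(\Gr)$ it
is $\sS$, with Frobenius acting by $q^i$ in degree $2i$.

We use two standard facts on actions of $\Gm$. Hyperbolic restriction means
restriction to the attracting locus, followed by direct image with compact support
to the fixed locus. It preserves purity of equivariant complexes \cite{Braden}.
Next, {\it localize} the equivariant derived category by inverting the generator of
$\rH^2_{\Gm}({\rm pt})$. A complex that vanishes on the fixed locus then becomes
zero. After localization, restriction to the fixed locus is therefore fully
faithful, commutes with $\RGc$, and is isomorphic to hyperbolic restriction.

\section{The main statements}

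The form $f$ defines a homomorphism $N\to\fg_2\to\Ga$. Taking loops and then the
residue gives $\chi:LN\to\Ga$, which vanishes on $L^{\geq0}N$. Fix a nontrivial
additive character $\psi$ of $k$. Wherever a function $\chi$ has been defined, we
write $\cL=\chi^*\cL_\psi$ for the pullback of the Artin--Schreier sheaf. This
applies in particular to $S_N=LNe_0$.

\begin{theorem}\label{main1}
There is an admissible cover $\tO$ of $\OO$ which dominates every admissible cover.
The ring $\Ql[\tO]$ is concentrated in even degrees, and there are isomorphisms,
functorial in $V$,
$$
\rH_c^{-i}(S_N,\cA_V\otimes\cL)^*\cong\Hom_{G^\vee}(V,\Ql[\tO]^i).
$$
There is an automorphism $\sigma$ of $\tO$ over $\OO$ such that Frobenius acts on
$\rH_c^{-2i}$ as $q^{-i}$ times the transpose of $\sigma$.
\end{theorem}

For $n\geq1$, let $N_n\subset LN$ be the closed subgroup generated by the
$U_{\alpha,i}$ with $\langle\alpha,h\rangle\geq2$ and
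$i\geq n(1-\langle\alpha,h\rangle)$. These groups exhaust $LN$ and are normalized
by $L^{\geq0}U$. For $\nu\in X^\vee_+$, the stabilizer of $e_\nu$ in $LU$ lies in
$L^{\geq0}U$. Hence
\begin{equation}\label{cell}
X_{n,\nu}:=N_nL^{\geq0}Ue_\nu\cong N_n\times^{L^{\geq0}N}(L^{\geq0}Ue_\nu).
\end{equation}
This is an affine space, closed in $S_\nu$, and the first factor defines a function
$\chi$ on it. Let $\cI_{n,\nu}$ be the intersection complex of its closure with
coefficients in $\cL$, shifted so that its restriction to $X_{n,\nu}$ is $\cL$.

\begin{theorem}\label{main2}
Let $\lambda\in X^\vee_+$.
\begin{enumerate}
\item For all $\nu\in X^\vee_+$, $n\geq1$ and $i\in{\mathbb Z}$,
$$
\rH^{2\langle\rho,\nu\rangle-i}(\Gr,\cA_\lambda\otimes\cI_{n,\nu})^*\cong
\Hom_{G^\vee}\bigl(V(\lambda),V(\nu)\otimes\Ql[\tO]^i\bigr).
$$
\item Let $y\in\Gr(\bar k)$, and suppose that $\chi$ vanishes on its stabilizer in
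$LN$. For $n$ large, $\RGc(LNy,\cA_\lambda\otimes\cL)$ is, up to a shift, the stalk
at $y$ of ${\rm IC}(\bar X_{n,\lambda},\cL^{-1})$.
\item If $\nu=0$, or if $h$ is the cocharacter of the regular orbit, then
$\cI_{n,\nu}$ is the extension of $\cL$ by zero.
\end{enumerate}
\end{theorem}

For the regular orbit $N=U$ and $\OO=\{0\}$. Parts (1) and (3), with $n$ large, then
give the formula of \cite[Theorem 3.2]{NP}.

The cover can be described more concretely. Suppose that the characteristic is very
good. After conjugation over $\bar k$, choose a Levi subgroup $L\supset T$ in which $f$ is
distinguished, with cocharacter $h$. Let $\hO_L$ be the universal
$L^\vee_{\rm ad}$-equivariant cover of the dual orbit for $L$, and let $\hO$ be the
cover birationally induced from it. By \cite[Chapter 9]{LMM}, $\hO$ covers $\OO$ and
its canonical quantization has infinitesimal character $h/2$. As for every
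birationally induced cover, $\Ql[\hO]$ is isomorphic as a $G^\vee$-module to
${\rm Ind}_{L^\vee}^{G^\vee}\Ql[\hO_L]$.

\begin{proposition}\label{refined}
In very good characteristic, $\tO\cong\hO$.
\end{proposition}

\section{Relevant orbits}

Put $x=-h/2$. Let $K_x$ be the parahoric subgroup generated by $L^{\geq0}T$ and the
$U_{\alpha,i}$ with $2i+\langle\alpha,h\rangle\geq0$. We have
$K_x=\bar G\ltimes K_x^+$, where $K_x^+$ is the pro-unipotent radical, and $\bar G$ is
generated by $T$ and the $U_{\alpha,i}$ with $2i+\langle\alpha,h\rangle=0$. Let
$\bar N$ and $\bar P^-$ be the subgroups of $\bar G$ on which $h$ has positive and
nonpositive weights. Set
$$
H=\bar NK_x^+,\qquad I=\bar P^-K_x^+,\qquad N_x=H\cap LN.
$$
The groups $MH$ and $I$ are parahoric. Inspection of root subgroups gives
$$
H=N_x(H\cap K),\qquad H\cap K\subset K_x^+,\qquad \bar P^-\subset K,\qquad
N_x\subset N_1.
$$
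The restriction of $\chi$ to $N_x$ extends to a homomorphism $\chi:H\to\Ga$ which is
trivial on $K_x^+$. The orbit
$$
X=He_0=N_xe_0
$$
is an affine space, whose dimension we call $d$. It is closed in $S_N$ and open in
$K_xe_0$. Its closure $Z$ in $\Gr$ is therefore stable under $K_x$.

Let $\Gamma$ be a group acting on $\Gr$ and equipped with a homomorphism
$\chi:\Gamma\to\Ga$. A point is {\it $\Gamma$-relevant} if $\cL$ is trivial on its
stabilizer. A complex which is $(\Gamma,\cL^{-1})$-equivariant has zero stalk at all
other points.

\begin{lemma}\label{relevant}
\begin{enumerate}
\item Every $H$-relevant point of $Z$ lies in $X$.
\item Every $H$-relevant point of $S_N$ lies in $X$.
\item Every $LN$-relevant point of $\bar S_N$ lies in $S_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Bruhat decomposition, a point of $\Gr$ can be written $y=ume_\nu$ with $u\in H$
and $m\in M$. If $\fg_\alpha\subset\fg_2$ and $\langle\alpha,\nu\rangle<0$, the
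conjugate of $U_{\alpha,-1}$ by $um$ lies in $H$ and fixes $y$. On this subgroup
$\chi$ is the linear form $f\circ\Ad(m)$. By Lemma \ref{semistable}, an $H$-relevant
point therefore satisfies $(\nu,h)\geq0$.

(1) If $y\in Z$, then $e_\nu\in Z$. Choose an alcove whose closure contains $x$.
By the description of the Bruhat order, $\nu$ is obtained from a point at distance
$|x|$ from $x$ by successive reflections, each in a wall separating the current point
from this alcove. Such a reflection does not increase the distance to $x$. Thus
$|\nu+h/2|\leq|h/2|$, that is, $|\nu|^2+(\nu,h)\leq0$. So $\nu=0$ and $y\in X$.

(2) Write $u=u^+u^0u^-$, with factors in $H\cap LU_h$, $H\cap LM$ and $H\cap LU_h^-$.
If $y\in S_N$, the point $y'=(u^+)^{-1}y$ lies in $LU_he_0$. The limits of $h(t)y'$
at $t=0$ and $t=\infty$ are $e_0$ and $u^0me_\nu$. The closure of $LU_he_0$ is stable
under $L^{\geq0}M$ and lies in $\bar S_0$. Hence $\nu\leq0$, and so $(\nu,h)=0$.

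The weight of $h$ on the fibre of the ample determinant bundle at $u^0me_\nu$ is a
multiple of $(\nu,h)$. The two limits thus have the same weight, which is possible
only if $y'$ is fixed by $h$. Therefore $y'=e_0$ and $y\in X$.

(3) Now write $y=ume_\nu$ with $u\in LU_h$ and $m\in L^{\geq0}M$, using the Iwasawa and
Cartan decompositions. The group $LU_h$ normalizes $LN$ and preserves $\chi$. The
argument of the first paragraph, applied with $m$ modulo $\vp$, gives $(\nu,h)\geq0$.
If $y\in\bar S_N$, its limit $me_\nu$ under $h$ lies in $\bar S_N$, and so does
$e_\nu$. Hence $\nu\leq0$ and $(\nu,h)=0$, so that $\nu$ is in the coroot lattice of $M$.
Thus $y$ lies in the neutral component of the affine Grassmannian of $MU_h$. This
component is locally closed in $\Gr$, and $S_N$ is closed in it, being a fibre of the
map to the affine Grassmannian of $MU_h/N$. So $y\in S_N$.
\end{proof}

\section{Averaging and purity}

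Let $\cD\subset D(\Gr)$ be the category of $(H,\cL^{-1})$-equivariant complexes. As $H$
is pro-unipotent, it is a full triangulated subcategory. Let $j:X\to\Gr$ be the
inclusion. For $A\in D_K(\Gr)$, put
$$
\Delta=j_!\cL^{-1}[d](d/2),\qquad \Phi(A)=\Delta*A\in\cD,\qquad
\cF(A)=\RGc(X,A\otimes\cL).
$$
By Lemma \ref{relevant}(1), an object of $\cD$ supported on $Z$ vanishes outside $X$,
so it is a direct sum of shifts of $\Delta$. In particular $j_!\cL^{-1}=j_*\cL^{-1}$.
Hence $\Delta$ is a simple perverse sheaf of weight $0$, and
$\Hom^\bullet(\Delta,\Delta)=\Ql$.

Let $\Av_K:D(\Gr)\to D_K(\Gr)$ be the right adjoint of the forgetful functor. The
complex underlying $\Av_K(E)$ is the ordinary direct image of $\Ql\boxtimes E$ under
the action map of a large finite-dimensional quotient of $K$.

\begin{lemma}\label{average}
\begin{enumerate}
\item One has $\Phi(A)|_Z=\Delta\otimes\cF(A)$. Consequently
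$\Hom^i(\Phi(A),\Delta)=\rH^{-i}(\cF(A))^*$.
\item If $X'\subset S_N$ is closed, is stable under $N_x$ and contains $X$, then the
restriction $\RGc(X',A\otimes\cL)\to\cF(A)$ is an isomorphism.
\item For $E\in\cD$ one has $\Hom^i(\Phi(A),E)=\Hom^{i+d}(A,E)(d/2)$. So $\Phi$ has
the right adjoint $\Phi^R=\Av_K[d](d/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a large quotient of $N_x$, of finite dimension $r$, and let $a$ be its
action map. The fibres of $\Gamma\to X$ are affine spaces of dimension $r-d$, so
\begin{equation}\label{action}
\Phi(A)=a_!(\cL^{-1}\boxtimes A)[2r-d](r-d/2).
\end{equation}
Take the stalk at $e_0$ and substitute $u^{-1}$ for $u\in\Gamma$. This gives
$\Phi(A)_{e_0}=\cF(A)[d](d/2)$, whence (1). Part (3) follows from \eqref{action} and
the equality $a^!E=\cL^{-1}\boxtimes E[2r](r)$.

For (2), let $X''=X'\setminus X$. By \eqref{action} and the projection formula,
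$\RGc(X'',\Phi(A)\otimes\cL)$ is a shift and twist of $\RGc(X'',A\otimes\cL)$. It
vanishes by Lemma \ref{relevant}(2).
\end{proof}

Let $\phi(t)$ be the composite of $h(t)$ with the loop rotation $\vp\mapsto t^2\vp$.
This action of $\Gm$ has weight $2i+\langle\alpha,h\rangle$ on $U_{\alpha,i}$. It
preserves $\chi$, so $\Delta$ and the $\Phi(\cA_V)$ are equivariant for it. The
components of its fixed locus in $\Gr$ are the orbits $\bar Ge_\nu$, with attracting
loci $K_xe_\nu$. Put $Y=\bar Ge_0$. The fixed locus in $X$ is $X\cap Y=\bar Ne_0$, an
affine open subset of $Y$.

\begin{lemma}\label{pure}
The group $\rH^i(\cF(\cA_V))$ is pure of weight $i$.
\end{lemma}

\begin{proof}
The convolution $\Phi(\cA_V)$ is pure of weight $0$, and hence so is its hyperbolic
restriction to $Y$. The fibres of $K_xe_0\to Y$ are orbits of $K_x^+$. They are affine
spaces of some dimension $s$, on which $\Phi(\cA_V)$ is constant. The hyperbolic
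restriction is thus $\Phi(\cA_V)|_Y[-2s](-s)$. On the open subset $X\cap Y$, the pure
complex $\Phi(\cA_V)|_Y$ equals $\cL^{-1}[d](d/2)\otimes\cF(\cA_V)$. The lemma follows.
\end{proof}

\section{Convolution and fusion}

Put $\sR=\sA(\Delta)$. By Lemma \ref{average},
\begin{equation}\label{ring}
\Hom_{G^\vee}(V,\sR^i)=\rH_c^{-i}(S_N,\cA_V\otimes\cL)^*.
\end{equation}
In particular $\sR^{G^\vee}=\Ql$. The centre of $G^\vee$ acts trivially on $\sR$, since
$S_N$ lies in the neutral component of $\Gr$. The functor $\Phi$ induces a
homomorphism of graded $G^\vee$-algebras $\sS\to\sR$.

\begin{proposition}\label{commutative}
The algebra $\sR$ is graded-commutative.
\end{proposition}

\begin{proof}
Let $A=\cA_V$ and $A'=\cA_{V'}$ be supported on the neutral component. Identify the
twisted product $\Gr\,\tilde\times\,\Gr$ with $\Gr\times\Gr$, so that the convolution
map is the second projection. Let $C$ be the complex
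$(A\tbox A')\otimes{\rm pr}_2^*\cL$ on $\Gr\times S_N$.

Let $y\in\bar S_N\setminus S_N$. The restriction of $A\tbox A'$ to $\{y\}\times S_N$ is
equivariant under the stabilizer of $y$ in $LN$. By Lemma \ref{relevant}(3), $\cL$ is
nontrivial on this connected group, so $\RGc(\{y\}\times S_N,C)=0$. We obtain maps
\begin{equation}\label{coproduct}
\RGc(\Gr\times S_N,C)\longrightarrow\RGc(\bar S_N\times S_N,C)
\stackrel{\sim}{\longleftarrow}\RGc(S_N\times S_N,C).
\end{equation}
The first term is $\cF(A*A')$. The last is $\cF(A)\otimes\cF(A')$, because
$S_N\times S_N=LN\times^{L^{\geq0}N}S_N$, the map $\chi$ is a homomorphism, and
$L^{\geq0}N$ is pro-unipotent. Write $c_{A,A'}$ for the composite map.

We claim that the product of $\sR$ is the transpose of $c_{A,A'}$. Restriction maps
\eqref{coproduct} to the analogous diagram for $\Gr\times X$, $Z\times X$ and
$X\times X$. There the second arrow is invertible by Lemma \ref{relevant}(1), and the
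restriction is an isomorphism on the outer terms by Lemma \ref{average}(2). On the
other hand, let $\kappa:\Phi(A)\to\Delta\otimes\cF(A)$ be the restriction to $Z$. By
definition, the product is the transpose of the stalk of $\kappa*A'$ at $e_0$. This
map restricts the intermediate point of the convolution to $Z$. Since $Z$ is stable
under $N_x$, the substitution made in the proof of Lemma \ref{average} identifies it
with the restriction from $\Gr\times X$ to $Z\times X$. This proves the claim.

Now consider the Beilinson--Drinfeld Grassmannians of $N$ and $G$ over
${\mathbb A}^2$. The sum of residues extends $\chi$ to the first. Restrict to it the
fusion product of $A$ and $A'$ \cite[\S5]{MV}, tensor with $\cL$, and let $\mathcal G$
be the direct image with compact support on ${\mathbb A}^2$. The stalks of
$\mathcal G$ on the diagonal are $\cF(A*A')$. Off the diagonal, the K\"unneth formula
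identifies $\mathcal G$ with the constant complex $\cF(A)\otimes\cF(A')$.

The construction \eqref{coproduct} can be made in this family. On the global
convolution space, one requires the first modification to lie in $\bar S_N$, and then
in $S_N$. The difference of these two loci is empty off the diagonal, and contributes
zero on the diagonal. The smaller locus is the global convolution space of $N$. Its
direct image is the constant complex $\cF(A)\otimes\cF(A')$, again because the
structure group is pro-unipotent. We thus get a morphism
$$
\mathcal G\longrightarrow\bigl(\cF(A)\otimes\cF(A')\bigr)_{{\mathbb A}^2}
$$
which is the K\"unneth isomorphism off the diagonal and $c_{A,A'}$ on it.

Performing the two modifications in the other order gives a second morphism, equal to
the first off the diagonal. The two agree on cohomology sheaves, since a constant
sheaf has no nonzero section supported on the diagonal. On the neutral component, the
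commutativity constraint of the Satake category is the one given by fusion. So
$c_{A,A'}$ and $c_{A',A}$ agree on cohomology up to the exchange of factors, as required.
\end{proof}

\section{Duality}

\begin{lemma}\label{hopf}
For $A\in D_K(\Gr)$, the map $b\otimes\tau\mapsto\tau\circ\Phi^R(b)$ is an isomorphism
$$
\Hom^\bullet(\Phi A,\Delta)\otimes\Hom_K^\bullet(\Phi^R\Delta,\delta)
\longrightarrow\Hom_K^\bullet(\Phi^R\Phi A,\delta).
$$
\end{lemma}

\begin{proof}
The map is defined for every $E\in\cD$ in place of $\Phi A$. It is a morphism of
cohomological functors of $E$, and it is bijective for $E=\Delta$. It is therefore
bijective for all $E$ supported on $Z$.

Let $\Psi$ be the extension by zero of $\cL^{-1}[d]$ from $HI/I\cong\bar N$ to $LG/I$.
Its support lies in $K_x/I$. Let $C$ be the extension by zero of the constant sheaf on
$Ie_0=K_x^+e_0$. The map $\bar N\times K_x^+e_0\to X$ is an isomorphism, so
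$\Delta=\Psi*C$ up to a twist. Thus $\Phi A=\Psi*B$, where $B=C*A\in D_I(\Gr)$. Let $B_0$
be the extension by zero of $B|_{\Gr\setminus Z}$. We have a distinguished triangle in
$\cD$
$$
\Psi*B_0\longrightarrow\Phi A\longrightarrow\Psi*(B|_Z).
$$
As $Z$ is stable under $K_x$, the third term is supported on $Z$ and the first vanishes
on $Z$. In particular $\Hom^\bullet(\Psi*B_0,\Delta)=0$. It remains to prove that
$\Av_K(\Psi*B_0)$ has zero stalk at $e_0$.

The convolution map is proper on supports, and the twisted product is locally a
product. The K\"unneth formula for ordinary direct images therefore gives
$$
\Av_K(\Psi*B_0)=\Av_K(\Psi)*B_0 .
$$
By proper base change, the stalk of the right side at $e_0$ involves only the stalks of
$B_0$ at the points $g^{-1}e_0$, for $gI$ in the support of $\Av_K(\Psi)$. This support
lies in the closure of $KK_x/I$. The condition $g^{-1}e_0\in Z$ is closed and holds on
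$KK_x$. So all these stalks of $B_0$ are zero.
\end{proof}

\begin{proposition}\label{free}
The $\sS$-module $\sR$ is finitely generated. For each $i$, multiplication is an
isomorphism
$$
\sR\otimes\Ext^i_\sS(\sR,\sS)^{G^\vee}\longrightarrow\Ext^i_\sS(\sR,\sS).
$$
\end{proposition}

\begin{proof}
For $B\in D_K(\Gr)$, define a graded equivariant $\sS$-module $\sM(B)$ by
$$
\Hom_{G^\vee}(V,\sM(B))=\Hom_K^\bullet(\cA_V,B).
$$
Then $\sM(\cA_V)=\sS\otimes V$. The $\cA_V$ generate the triangulated category
$D_K(\Gr)$, so $\sM(B)$ is finitely generated, and it vanishes only if $B=0$. By
adjunction $\sM(\Phi^R\Phi\cA_V)=\sR\otimes V$, and $\sM\Phi^R$ induces on morphisms the
identification \eqref{modules}. This proves the first assertion.

Given $B=B_0$, choose triangles $B_{s+1}\to P_s\to B_s$, where $P_s$ is a finite sum of
shifts of objects $\cA_V$ and $\sM(P_s)\to\sM(B_s)$ is onto. After at most $\dim G$ steps,
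$\sM(B_s)$ is free, and we can take $P_s=B_s$. These triangles give the usual spectral
sequence of universal coefficients
$$
E_2^{i,j}=\bigl(\Ext^i_\sS(\sM(B),\sS)^{G^\vee}\bigr)^j
\Longrightarrow\Hom_K^{i+j}(B,\delta),
$$
where $j$ is the internal degree. From $E_2$ on it is independent of choices and
functorial in $B$. It is compatible with Frobenius when $B$ is defined over $k$.

Take $B=\Phi^R\Phi\cA_V$. By Lemma \ref{pure}, $\sM(B)$ is pure of weight $j$ in each
degree $j$, as is $\sS$. The Koszul complex shows the same for
${\rm Tor}^\sS_i(\sM(B),\Ql)$, and a minimal free resolution then shows that $E_2^{i,j}$
has weight $j$. Hence the spectral sequence degenerates, and $E_2^{i,j}$ is the part of
weight $j$ of the abutment.

The isomorphism of Lemma \ref{hopf} commutes with Frobenius, and on its first factor
degree and weight are equal. Take the parts where degree minus weight equals $i$. By
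functoriality of the spectral sequence, the natural map
$$
\Hom_{G^\vee}(V,\sR)\otimes\Ext^i_\sS(\sR,\sS)^{G^\vee}\longrightarrow
\Ext^i_\sS(\sR\otimes V,\sS)^{G^\vee}
$$
is bijective. As this holds for every $V$, the proposition follows.
\end{proof}

\begin{proposition}\label{cover}
There is a cover $\tO$ of a nilpotent orbit $\OO_1$ such that $\sR\cong\Ql[\tO]$ as
graded $G^\vee$-algebras over $\sS$. This ring is concentrated in even degrees.
\end{proposition}

\begin{proof}
Since $\sR^{G^\vee}=\Ql$, the invariants of positive degree in $\sS$ map to zero in $\sR$.
So the support of $\sR$ lies in the nilpotent cone. Let $c$ be its codimension in
$(\fg^\vee)^*$.

By Proposition \ref{commutative}, the odd elements of $\sR$ generate a nilpotent ideal
with commutative quotient. Choose a minimal prime $\mathfrak p$ of $\sR$ for which
$\sR/\mathfrak p$ has maximal dimension. It is stable under the connected group
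$G^\vee\times\Gm$. The spectrum of $\sR/\mathfrak p$ is finite over the closure of a
nilpotent orbit $\OO_1$ and maps onto it. The preimage of $\OO_1$ is a cover $\tO$. Its
complement has codimension at least $2$, because nilpotent orbits have even dimension.
Thus $\sR'=\Ql[\tO]$ is the normalization of $\sR/\mathfrak p$.

Put $\omega=\Ext^c_\sS(\sR,\sS)$ and $\omega'=\Ext^c_\sS(\sR',\sS)$. The map
$\omega'\to\omega$ is injective. Indeed, the cokernel of $\sR\to\sR'$ is supported in
codimension $>c$ and so has no $\Ext^c$, while the kernel is supported in codimension
$\geq c$ and so has no $\Ext^{c-1}$.

The module $\omega'$ is the canonical module of the normal ring $\sR'$. It consists of
the differential forms of top degree on $\tO$. It is freely generated by the top power
$\eta$ of the Kirillov--Kostant form, which is $G^\vee$-invariant. The image of $\eta$ in
$\omega$ is a nonzero invariant. By Proposition \ref{free}, some $\sR$-linear map
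$\omega\to\sR$ sends it to $1$. The composite
$$
\sR\longrightarrow\sR'\stackrel{\eta}{\longrightarrow}\omega'\longrightarrow\omega
\longrightarrow\sR
$$
is then the identity. Hence $\mathfrak p=0$, and $\sR$ has no odd part. Moreover the
torsion module $\sR'/\sR$ is a direct summand of the torsion-free $\sR$-module $\sR'$. It
is therefore zero.
\end{proof}

\section{Quantization}

Let $D_\phi$ be the derived category equivariant for the action $\phi$ of section 5, and
let $\sR_\hbar$ be the algebra $\sA(\Delta)$ formed in $D_\phi(\Gr)$. Since $\sR$ is even,
$\sR_\hbar$ is free over $\Ql[\hbar]$ and $\sR_\hbar/\hbar=\sR$. The functor $\Phi$ gives a
homomorphism $\sU_\hbar\to\sR_\hbar$. Put $\sR_1=\sR_\hbar/(\hbar-1)$.

The derivative of $\phi$ is proportional to $(h/2,1)$. By Theorem \ref{derived}, the map
$\sU\to\sR_1$ therefore factors through $\sU_{h/2}$. For the same reason, $\sU_{h/2}$ is the
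algebra $\sA(\delta)$ formed in $D_\phi(\Gr)$ and specialized at $\hbar=1$. Sign conventions
play no role here, since $h$ is conjugate to $-h$.

\begin{lemma}\label{quantization}
The algebra $\sR_1$ is a quantization of $\tO$.
\end{lemma}

\begin{proof}
Only the condition on commutators remains to be checked. Let
$u:\cA_{\fg^\vee}\to\delta[2]$ correspond to $\fg^\vee\subset\sU_\hbar$, and let
$a\in\Hom_\phi^\bullet(\Delta*\cA_V,\Delta)$. Since convolution is a bifunctor,
$$
(\Delta*u)\circ(a*\cA_{\fg^\vee})=a\circ(\Delta*\cA_V*u).
$$
By Theorem \ref{derived}, $\cA_V*u$ is the right action of $\fg^\vee$ on
$\sU_\hbar\otimes V$. So this equality reads $a(v)\xi=\xi a(v)-\hbar\,a(\xi.v)$.
\end{proof}

\begin{lemma}\label{maximal}
The kernel of $\sU\to\sR_1$ is $\sJ$. Consequently $\OO_1=\OO$, and $\tO$ is admissible.
\end{lemma}

\begin{proof}
Let $u:V\to\sU$ be an equivariant linear map with nonzero image in $\sR_1$. We show that
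$u(V)$ generates the unit left ideal of $\sU_{h/2}$. Two-sided ideals are stable under
$G^\vee$, so this implies that the kernel contains $\sJ$, and hence equals it.

After homogenization, $u$ is a morphism from $\cA_V$ to a shift of $\delta$. By
\eqref{modules}, it suffices to give it a right inverse in the localization of
$D_\phi(\Gr)$. By the facts recalled in section 2, it suffices to do so for its hyperbolic
restriction $u_Y$ to $Y$.

The proof of Lemma \ref{average}(1) is equivariant for $\phi$. Our hypothesis thus says
that $\cF(u)$ is nonzero after localization. So the functor
$$
\cF_Y=\RGc(X\cap Y,-\otimes\cL)
$$
does not kill $u_Y$. The source of $u_Y$ is pure, hence a direct sum of shifts of simple
perverse sheaves $B$. As $\phi$ acts trivially on $Y$, each component of $u_Y$ is a
polynomial in $\hbar$ whose coefficients are ordinary morphisms $B\to\delta[m]$, with
$m\geq0$.

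Since $X\cap Y$ is affine and open in $Y$, Artin's theorem \cite[4.1.2]{BBD} shows that
$\cF_Y(B)$ has no cohomology in negative degrees. Also $\cF_Y(\delta)=\Ql$. Hence $\cF_Y$
kills all the coefficients with $m>0$. Some coefficient with $m=0$ is therefore nonzero.
For this component $B\cong\delta$, and the component is a nonzero multiple of a power of
$\hbar$. This gives the right inverse.

Finally, $\sR_1$ is a finitely generated $\sU/\sJ$-module containing $\sU/\sJ$. The two
have the same associated variety, so $\OO_1=\OO$.
\end{proof}

\begin{lemma}\label{generated}
Let $E$ be a finitely generated $G^\vee_{\rm ad}$-equivariant left $\sR_1$-module. If the
centre of $\sU$ acts on the right of $E$ by the character $h/2$, then $E$ is generated by
its invariants.
\end{lemma}

\begin{proof}
Choose an equivariant surjection $\pi:\sR_1\otimes V\to E$, where $V$ is a representation
of $G^\vee_{\rm ad}$. Put $B=\Phi(\cA_V)$. By Theorem \ref{derived}, the right action of a
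central element $z$ on $\sR_1\otimes V$ corresponds to the endomorphism $B*z$ of $B$. This
is multiplication by a characteristic class of the tautological $K\rtimes\Gm$-torsor on
$\Gr$. At $\hbar=1$, the value of this class at the fixed point $e_\nu$ is $z(\nu+h/2)$.

Let $\nu$ be in the coroot lattice, and suppose that $\nu+h/2=w(h/2)$ with $w\in W$. Then
$y\mapsto\nu+wy$ is an element of the affine Weyl group fixing $x$. It belongs to the Weyl
group of $\bar G$, so $e_\nu\in Y$. We can therefore choose $z$ with $z(h/2)=1$, and with
$z(\nu+h/2)=0$ for the finitely many $e_\nu\notin Y$ in the support of $B$. The class of $z$
is nilpotent on the part of the fixed locus of this support lying outside $Y$. Replacing
$z$ by a power, we may assume that it is zero there.

Let $B_0$ be the extension by zero of $B|_{\Gr\setminus Z}$. Since $Y\subset Z$, the element
$z$ acts by zero on $B_0$ after localization. So $z:B\to B$ factors through $B|_Z$. This
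complex is an iterated extension of even shifts of $\Delta$, and it is their direct sum
because $\Hom_\phi^\bullet(\Delta,\Delta)=\Ql[\hbar]$ is even. By \eqref{modules}, the
endomorphism $z$ of $\sR_1\otimes V$ factors equivariantly through a sum of copies of
$\sR_1$. As $\pi=\pi\circ z$, the lemma follows.
\end{proof}

\begin{proposition}\label{largest}
The cover $\tO$ dominates every admissible cover $\OO'$.
\end{proposition}

\begin{proof}
Let $\sB$ be a quantization of $\OO'$ with kernel $\sJ$, and put
$E=\sR_1\otimes_{\sU/\sJ}\sB$. The three rings are noetherian domains, and $\sU/\sJ$ embeds
in the other two. Passing to skew fields of fractions shows that $E$ has positive rank over
$\sR_1$.

An equivariant good filtration of the $\sR_1$-module $E$ thus gives a nonzero equivariant
vector bundle ${\rm gr}(E)|_{\tO}$. Its class in the Grothendieck group is independent of
the filtration. Let $\Gamma$ be the stabilizer of a point of $\tO$. By Lemma
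\ref{generated}, one good filtration gives a quotient of a trivial bundle. So for every
good filtration, all composition factors of the fibre as a $\Gamma$-module are trivial.

Now use the tensor product filtration. Then ${\rm gr}(E)$ is a quotient of
$\Ql[\tO]\otimes_\sS\Ql[\OO']$ by a $G^\vee$-stable ideal. Over $\OO$, it is the structure
sheaf of a nonempty union of components of $\tO\times_\OO\OO'$. Its fibre is therefore the
permutation representation of $\Gamma$ on a nonempty finite subset of $\OO'$. Since all
composition factors are trivial, $\Gamma$ fixes each point of this subset. Any such point
defines an equivariant map $\tO\to\OO'$ over $\OO$.
\end{proof}

\section{End of the proofs}

\begin{proof}[Proof of Theorem \ref{main1}]
All assertions except the last follow from \eqref{ring}, Proposition \ref{cover}, Lemma
\ref{maximal} and Proposition \ref{largest}. Frobenius acts on $\sR$ by an equivariant
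automorphism of graded algebras, and it acts on $\sS^{2i}$ by $q^i$. Dividing it by $q^i$ in
degree $2i$ gives an automorphism of $\sR$ over $\sS$, hence an automorphism of $\tO$ over
$\OO$. We take its inverse for $\sigma$.
\end{proof}

Put $X_n=X_{n,0}=N_ne_0$ and $d_n=\dim X_n$. Let $\Delta_n$ be the extension by zero of
$\cL^{-1}[d_n](d_n/2)$ from $X_n$ to $\Gr$.

\begin{lemma}\label{clean}
The complex $\Delta_n$ is also the ordinary direct image of its restriction to $X_n$.
\end{lemma}

\begin{proof}
Let $K(n)$ be the $n$-th congruence subgroup of $K$. As in \cite{MW}, consider
$H_n=\vp^{-nh}K(n)\vp^{nh}$. We have $H_n=N_n(H_n\cap K)$. The character
$$
\xi\longmapsto{\rm res}(\vp^{-2n}f(\xi))\quad\text{of}\quad
K(n)/K(2n)=\vp^n\fg(\cO)/\vp^{2n}\fg(\cO)
$$
extends $\chi$ from $N_n$ to $H_n$, and the extension is trivial on $H_n\cap K$. So the
ordinary direct image is $(H_n,\cL^{-1})$-equivariant. After translation by $\vp^{nh}$, it
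suffices to show that the boundary of $K(n)e_{nh}$ has no $K(n)$-relevant point.

Let $ge_\mu$ be a relevant point of the closure, with $g\in K$ and $\mu\leq nh$ dominant.
Let $\bar g\in G$ be the reduction of $g$. Considering the stabilizer in $K(2n-1)$, we see
that $f\circ\Ad(\bar g)$ vanishes on the weight spaces of $\mu$ of weight $<2n$. By (O),
$|\mu|\geq|nh|$. So $\mu=nh$, and then $\bar g\in P^-$. The point thus lies in the affine
space $K(1)e_{nh}$. In this space $K(n)e_{nh}$ is closed, being an orbit of a unipotent
group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $E_\lambda=\Delta_n*\cA_\lambda$. By Lemma \ref{clean}, it is the direct image, both with
and without compact support, of a perverse sheaf under the affine map
$X_n\,\tilde\times\,\bar\Gr_\lambda\to\Gr$. It is therefore perverse. It is also pure, hence
semisimple.

The proofs of parts (1) and (3) of Lemma \ref{average} apply with $N_n$ in place of $N_x$.
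Part (2) of that lemma applies to $X'=X_n$. Hence
$\Hom^i(\Delta_n*\cA_V,\Delta_n)=\Hom_{G^\vee}(V,\sR^i)$. Taking
$V=V(\lambda)\otimes V(\nu)^*$ gives
\begin{equation}\label{ext}
\Hom^i(E_\lambda,E_\nu)=\Hom_{G^\vee}\bigl(V(\lambda),V(\nu)\otimes\Ql[\tO]^i\bigr).
\end{equation}
Since $\Ql[\tO]^0=\Ql$, each $E_\nu$ is simple.

The intersection $S_\nu\cap\bar\Gr_\nu$ equals $L^{\geq0}Ue_\nu$ and is open and dense in
$\bar\Gr_\nu$ \cite[5.1, 5.2]{NP}. So $E_\nu$ is supported on $\bar X_{n,\nu}$, and by
\eqref{cell} its restriction to $X_{n,\nu}$ is $\cL^{-1}[d_n+2\langle\rho,\nu\rangle]$, up to
a twist. Being simple, $E_\nu$ is ${\rm IC}(\bar X_{n,\nu},\cL^{-1})$. Its Verdier dual is
$\cI_{n,\nu}[d_n+2\langle\rho,\nu\rangle]$. Therefore
$$
\Hom^i(E_\lambda,E_\nu)\cong\Hom^{i+d_n}(\cA_\lambda,E_\nu)\cong
\rH^{2\langle\rho,\nu\rangle-i}(\Gr,\cA_\lambda\otimes\cI_{n,\nu})^*,
$$
and (1) follows from \eqref{ext}.

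By \eqref{action} for $N_n$, the stalk of $E_\lambda$ at $y$ is a shift of
$\RGc(N_ny,\cA_\lambda\otimes\cL)$. For $n$ large, $N_ny$ contains $LNy\cap\bar\Gr_\lambda$.
This proves (2).

For $\nu=0$, part (3) is Lemma \ref{clean}. In the regular case $M=T$, and the $H$-relevant
orbits are the $N_xe_\nu$ with $\nu$ dominant. The preceding argument, with $\Delta$ in place
of $\Delta_n$, shows that the $\Phi(\cA_\nu)$ are the intersection complexes of these orbits.
They are thus all the simple perverse sheaves of $\cD$. As $\tO$ is a point, they have no
extensions of positive degree, so each of them is an extension by zero. By \eqref{action},
$E_\nu$ is obtained from $\Phi(\cA_\nu)$ by averaging with compact support over $N_n$. It
therefore vanishes outside $N_ne_\nu=X_{n,\nu}$. Replacing $\psi$ by $\psi^{-1}$ gives (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{refined}]
By the result of \cite{LMM} quoted in section 3, $\hO$ is admissible. So $\tO$ dominates
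$\hO$. If $f$ is distinguished, then $\hO$ is universal, and the two covers are equal. In
general this applies to the derived group of $L$, whose cover is therefore $\hO_L$.

Choose a cocharacter of the centre of $L$ with centralizer $L$. It preserves $\chi$, and its
fixed locus in $S_N$ is the corresponding orbit $S_{N\cap L}$ for $L$. On the neutral
component of the affine Grassmannian of $L$, the hyperbolic restriction of $\cA_V$ is the
spherical sheaf of $V|_{L^\vee}$. Apply localization, and Theorem \ref{main1} for $G$ and for
$L$. All the cohomology is even, so we obtain
$$
\dim\Hom_{G^\vee}(V,\Ql[\tO])=\dim\Hom_{L^\vee}(V,\Ql[\hO_L])
=\dim\Hom_{G^\vee}(V,\Ql[\hO]).
$$
These dimensions are finite. Hence the inclusion $\Ql[\hO]\subset\Ql[\tO]$ is an equality.
\end{proof}

\noindent{\sc Example.} The cover and the automorphism $\sigma$ are both needed. Let
$G={\rm Sp}_4$ with $q$ odd. Let $N$ be the unipotent radical of the Siegel parabolic, and
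let $f$ be a nondegenerate binary quadratic form. Let $V(\lambda)$ be the representation of
dimension $5$ of ${\rm SO}_5$. Then $S_N\cap\bar\Gr_\lambda$ is the cone
${\mathbb A}^2/\{\pm1\}$ of symmetric matrices of rank at most $1$, on which
$\cA_\lambda=\Ql[4](2)$. A computation with Gauss sums shows that
$\RGc(S_N,\cA_\lambda\otimes\cL)$ is a line in degree $-2$. Frobenius acts on it by $q^{-1}$
if $f$ is split, and by $-q^{-1}$ otherwise.

On the dual side, $\OO$ is the sub-regular orbit of $\mathfrak{so}_5$, and $\tO$ is its double
cover, the minimal orbit of $\mathfrak{so}_6$. One has
$\Ql[\tO]^2=\mathfrak{so}_6=\mathfrak{so}_5\oplus V(\lambda)$, and the nontrivial deck
transformation acts by $-1$ on the second summand.

\begin{thebibliography}{99}
\small

\bibitem{ABG} S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, {\it Quantum groups, the loop
Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

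\bibitem{BV} D. Barbasch, D. Vogan, {\it Unipotent representations of complex semisimple
groups}, Ann. of Math. 121 (1985).

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\it Faisceaux pervers}, Ast\'erisque
100 (1982).

\bibitem{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, {\it Relative Langlands duality},
arXiv:2409.04677.

\bibitem{BF} R. Bezrukavnikov, M. Finkelberg, {\it Equivariant Satake category and
Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem{BGMRR} R. Bezrukavnikov, D. Gaitsgory, I. Mirkovi\'c, S. Riche, L. Rider, {\it An
Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem{BK} W. Borho, H. Kraft, {\it \"Uber die Gelfand-Kirillov-Dimension}, Math. Ann. 220
(1976).

\bibitem{Braden} T. Braden, {\it Hyperbolic localization of intersection cohomology},
Transform. Groups 8 (2003).

\bibitem{BFN} A. Braverman, M. Finkelberg, H. Nakajima, {\it Ring objects in the equivariant
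derived Satake category from Coulomb branches}, with an appendix by G. Lonergan, Adv. Theor.
Math. Phys. 23 (2019).

\bibitem{CHS} R. Cass, T. van den Hove, J. Scholbach, {\it Exponential motives on the affine
Grassmannian}, arXiv:2603.23435.

\bibitem{CDT} O. Chacaltana, J. Distler, Y. Tachikawa, {\it Nilpotent orbits and
codimension-two defects of 6d $N=(2,0)$ theories}, Internat. J. Modern Phys. A 28 (2013).

\bibitem{CP} M. Clarke, A. Premet, {\it The Hesselink stratification of nullcones and base
change}, Invent. Math. 191 (2013).

\bibitem{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen, {\it Geometric realization of
Whittaker functions and the Langlands conjecture}, J. Amer. Math. Soc. 11 (1998).

\bibitem{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, {\it Whittaker patterns in the geometry of
moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem{GW} D. Gaiotto, E. Witten, {\it S-duality of boundary conditions in $N=4$ super
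Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009).

\bibitem{Ginzburg} V. Ginzburg, {\it Perverse sheaves on a loop group and Langlands' duality},
arXiv:alg-geom/9511007.

\bibitem{ILZ} A. Iyengar, M. Lin, K. Zou, {\it Geometric Casselman--Shalika in mixed
characteristic}, arXiv:2408.07953.

\bibitem{Kawanaka} N. Kawanaka, {\it Generalized Gelfand--Graev representations and Ennola
duality}, Adv. Stud. Pure Math. 6 (1985).

\bibitem{Kempf} G. Kempf, {\it Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem{LS} R. Larson, M. Sweedler, {\it An associative orthogonal bilinear form for Hopf
algebras}, Amer. J. Math. 91 (1969).

\bibitem{LMM} I. Losev, L. Mason-Brown, D. Matvieievskyi, {\it Unipotent ideals and
Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem{Lusztig} G. Lusztig, {\it Singularities, character formulas, and a $q$-analog of weight
multiplicities}, Ast\'erisque 101--102 (1983).

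\bibitem{MV} I. Mirkovi\'c, K. Vilonen, {\it Geometric Langlands duality and representations of
algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem{MW} C. M{\oe}glin, J.-L. Waldspurger, {\it Mod\`eles de Whittaker d\'eg\'en\'er\'es pour
des groupes $p$-adiques}, Math. Z. 196 (1987).

\bibitem{Nakajima} H. Nakajima, {\it S-dual of Hamiltonian $G$ spaces and relative Langlands
duality}, arXiv:2409.06303.

\bibitem{NP} B.C. Ng\^o, P. Polo, {\it R\'esolutions de Demazure affines et formule de
Casselman-Shalika g\'eom\'etrique}, J. Algebraic Geom. 10 (2001).

\bibitem{Premet} A. Premet, {\it Nilpotent orbits in good characteristic and the Kempf--Rousseau
theory}, J. Algebra 260 (2003).

\bibitem{Sakellaridis} Y. Sakellaridis, {\it Spherical functions on spherical varieties}, Amer.
J. Math. 135 (2013).

\bibitem{Sandvik} C. Sandvik, {\it A Betti geometric Casselman--Shalika equivalence},
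arXiv:2604.01423.

\end{thebibliography}
\end{document}
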